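\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\Alg}{\mathcal A}
\newcommand{\Bl}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\ba}{\mathbf a}
\newcommand{\bT}{\mathbf T}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform large deviations and continuity of dimensions]{Uniform large deviations for matrix products and the continuity of dimensions on typical self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

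\keywords{Self-affine sets, Lyapunov dimension, Lyapunov exponents, Gibbs measures, large deviations, H\"older continuity}
\thanks{2020 {\it Mathematics Subject Classification}: 28A80, 37C45, 37H15, 60F10}

\begin{abstract}
Let $\mu$ be a Gibbs measure on a transitive subshift of finite type over $\{1,\ldots,m\}$, and let $\bT=(T_1,\ldots,T_m)$ be a tuple of invertible real $d\times d$ matrices. We prove that the singular values of $T_{x_1}\cdots T_{x_n}$ satisfy an exponential large deviation estimate whose constants depend on $\bT$ only through $\max_i\|T_i^{\pm1}\|$. No irreducibility or proximality is assumed. It follows that, in every dimension, the Lyapunov exponents are locally log-H\"older functions of $\bT$, and are locally H\"older wherever they are simple. In particular, the almost sure dimension of the projection of $\mu$ to a self-affine set with linear parts $\bT$ is continuous in $\bT$. This answers a question of Feng, Lo and Ma for Gibbs measures. We also show that the answer is negative for general ergodic measures and general subshifts.
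\end{abstract}

\maketitle

\section{Introduction}\label{S1}

We study how the almost sure dimension of a projected measure on a self-affine set varies with the linear parts of the defining maps.

Let $\sigma$ be the left shift on $\Sigma=\{1,\ldots,m\}^\N$, and let $\bT=(T_1,\ldots,T_m)\in{\rm GL}_d(\R)^m$. We write $T_I=T_{i_1}\cdots T_{i_n}$ for a word $I=i_1\cdots i_n$, $[I]$ for the cylinder of $I$, and $x|n=x_1\cdots x_n$ for $x\in\Sigma$. If the $T_i$ are contractions, then each $\ba=(a_1,\ldots,a_m)\in\R^{md}$ gives a coding map
$$
\pi^\ba(x)=\sum_{n\ge0}T_{x|n}\,a_{x_{n+1}},
$$
whose image is the self-affine set of the system $\{T_iz+a_i\}_{i=1}^m$.

Denote the singular values of a matrix by $\alpha_1\ge\alpha_2\ge\cdots$. For an ergodic measure $\mu$ on $\Sigma$ and $1\le k\le d$, put
\begin{equation}\label{e-Ln}
L_{k,n}(\bT,\mu)=\int\log\big(\alpha_1(T_{x|n})\cdots\alpha_k(T_{x|n})\big)\,d\mu(x)
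\end{equation}
and $\Lambda_k(\bT,\mu)=\lim_n L_{k,n}(\bT,\mu)/n$. With $\Lambda_0=0$, the {\it Lyapunov exponents} are the differences $\lambda_k=\Lambda_k-\Lambda_{k-1}$. Define $\Lambda_s$ for $s\in[0,d]$ by linear interpolation, and set
$$
\Delta(\bT,\mu)=\max\{s\in[0,d]:\ h(\mu)+\Lambda_s(\bT,\mu)\ge0\},
$$
where $h(\mu)$ is the entropy. This is the {\it Lyapunov dimension} of $\mu$, truncated at $d$.

Suppose that $\|T_i\|<1/2$ for all $i$. Falconer \cite{Fal88} and Solomyak \cite{Sol98} found the dimension of $\pi^\ba(\Sigma)$ for Lebesgue almost every $\ba$. By the work of Jordan, Pollicott and Simon \cite{JPS07} (see also \cite{Ros14}), the measure $\pi^\ba_*\mu$ is exact dimensional with dimension $\Delta(\bT,\mu)$ for almost every $\ba$. Feng, Lo and Ma \cite{FLM} obtained almost sure formulas for the projections of all Borel probability measures and all analytic subsets of $\Sigma$. For progress on specific translations, see \cite{BHR19,LPZ}.

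In the last section of \cite{FLM}, it is asked when these formulas are continuous in $\bT$. For the whole set $\Sigma$, continuity was proved by Feng and Shmerkin \cite{FS14}, and Morris \cite{Mor16} gave a quantitative proof. For an ergodic measure, the question leads to the continuity of Lyapunov exponents.

That problem has a long history. For Bernoulli measures, Furstenberg and Kifer \cite{FK83} and Hennion \cite{Hen84} proved continuity of $\lambda_1$ under irreducibility assumptions. Le Page \cite{LeP89} proved local H\"older continuity under strong irreducibility and proximality. The difficulty is at reducible tuples. In dimension two, continuity at all tuples was established by Bocker and Viana \cite{BV17} for Bernoulli measures, by Malheiro and Viana \cite{MV15} for Markov measures, and by Backes, Brown and Butler \cite{BBB18} for Gibbs measures and fibre-bunched cocycles. Avila, Eskin and Viana \cite{AEV} proved continuity for independent products in every dimension. Moduli of continuity at reducible tuples were obtained for Bernoulli measures in dimension two. Tall and Viana \cite{TV20} gave pointwise H\"older and log-H\"older bounds. Duarte and Klein \cite{DK20} gave a locally uniform subexponential large deviation estimate, and a local weak H\"older modulus, when $\lambda_1>\lambda_2$.

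We work with the following class of measures. Let $A$ be an irreducible $m\times m$ matrix with entries in $\{0,1\}$. A word is {\it admissible} if $A_{ij}=1$ for all consecutive letters $i,j$ in it, and $\Sigma_A\subset\Sigma$ is the associated subshift. For $c\in(0,1)$, let $\G_c(A)$ be the set of $\sigma$-invariant probability measures $\mu$ on $\Sigma_A$ such that
\begin{equation}\label{e-class}
\mu([i])\ge c\quad\mbox{and}\quad\mu([IJ])\ge c\,\mu([I])\mu([J])
\end{equation}
for every letter $i$ and every admissible word $IJ$. Bernoulli measures, irreducible Markov measures, Gibbs measures of H\"older potentials and invariant quasi-Bernoulli measures all belong to such a class. Each $\mu\in\G_c(A)$ is ergodic, because by \eqref{e-class} an invariant set of positive measure occupies a fixed proportion of every admissible cylinder. For $R\ge1$, let
$$
\K_R=\{\bT\in{\rm GL}_d(\R)^m:\ \|T_i\|\le R\mbox{ and }\|T_i^{-1}\|\le R\mbox{ for all }i\},
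$$
with the distance $\|\bT-\bT'\|=\max_i\|T_i-T_i'\|$.

Our main result is a large deviation estimate which is uniform over all of $\K_R$.

\begin{thm}\label{thm-ldt}
Given $d,A,c$ and $R$, there are $C,\beta\ge1$ such that
$$
\mu\Big\{x:\ \Big|\frac1n\log\alpha_k(T_{x|n})-\lambda_k(\bT,\mu)\Big|>\epsilon\Big\}\le C\exp(-\epsilon^\beta n/C)
$$
for all $\bT\in\K_R$, $\mu\in\G_c(A)$, $1\le k\le d$, $0<\epsilon\le1$ and $n\ge1$.
\end{thm}

It has the following consequences for the exponents.

\begin{thm}\label{thm-mod}
Given $d,A,c$ and $R$, there are $C,\theta>0$ such that the following properties hold for $\mu\in\G_c(A)$, $\bT,\bT'\in\K_R$ and $1\le k\le d$.
\begin{itemize}
\item[(i)] For every $n\ge1$,
$$
0\le\frac1nL_{k,n}(\bT,\mu)-\Lambda_k(\bT,\mu)\le Cn^{-\theta}.
$$
Consequently, $\lambda_k$ is jointly continuous on ${\rm GL}_d(\R)^m\times\G_c(A)$, where $\G_c(A)$ carries the weak$^*$ topology.
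\item[(ii)] If $0<\|\bT-\bT'\|<1/2$, then
$$
|\lambda_k(\bT,\mu)-\lambda_k(\bT',\mu)|\le C\Big(\log\frac1{\|\bT-\bT'\|}\Big)^{-\theta}.
$$
\item[(iii)] Let $k<d$ and $0<g\le1$. If $\lambda_k-\lambda_{k+1}\ge g$ at both $(\bT,\mu)$ and $(\bT',\mu)$, then
$$
|\Lambda_k(\bT,\mu)-\Lambda_k(\bT',\mu)|\le C_g\|\bT-\bT'\|^{g^\beta/C},
$$
where $C_g$ depends only on $g,d,A,c,R$. Consequently, each Lyapunov exponent is H\"older continuous on a neighbourhood of any tuple at which it is simple.
\end{itemize}
\end{thm}

As far as we know, even the continuity in (i) is new for Markov and Gibbs measures when $d\ge3$. Near reducible tuples, Theorem \ref{thm-ldt} and the local H\"older continuity in (iii) seem to be new already for Bernoulli measures with $d=2$. The proof does not use the continuity theorems quoted above. It therefore gives a short proof of the theorem of Avila, Eskin and Viana for a fixed finite alphabet and positive weights. Their theorem also covers arbitrary compactly supported distributions, which ours does not.

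We can now answer the question of \cite{FLM} for these measures. For them, each of the four dimension formulas in \cite[Theorem 1.1(ii)]{FLM} has the value $\Delta(\bT,\mu)$.

\begin{thm}\label{thm-dim}
Let $\mu\in\G_c(A)$, and let $\mathcal U$ be the set of $\bT\in{\rm GL}_d(\R)^m$ with $\|T_i\|<1/2$ for all $i$. Then the almost sure dimension $\Delta(\bT,\mu)$ of $\pi^\ba_*\mu$ has the following properties.
\begin{itemize}
\item[(i)] It is continuous on $\mathcal U$. On $\mathcal U\cap\K_R$ it has a modulus of continuity as in Theorem \ref{thm-mod}(ii).
\item[(ii)] It is H\"older continuous near $\bT\in\mathcal U$ if $\lambda_k(\bT,\mu)>\lambda_{k+1}(\bT,\mu)$ for every $k\in\{1,\ldots,d-1\}$ with $|k-\Delta(\bT,\mu)|\le1$.
\end{itemize}
\end{thm}

Some assumption on $\mu$ is necessary. In Example \ref{ex-1} we construct an ergodic measure and a subshift for which the formulas of \cite{FLM} are discontinuous in $\bT$. The gap in Theorem \ref{thm-mod}(iii) cannot be dropped, by an example of Duarte, Klein and Santos \cite{DKS19}. The constants must depend on $c$, since $\lambda_1$ can jump when a Bernoulli weight tends to zero \cite{Kif82}.

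The proof of Theorem \ref{thm-ldt} has three ingredients.

First, we replace $\|T_I\|$ by the seminorm $\max_J\|T_IT_J\Pi\|$. Here $J$ runs over the words of bounded length, and $\Pi$ is an idempotent in the algebra generated by $\bT$ which selects a fastest growing component. In this seminorm the product grows at the top rate with probability bounded below, whatever its past (Proposition \ref{pro-crit}). The construction is an Archimedean analogue of the choice of lattice in Ribet's lemma \cite{Rib76,Bel03}. Its purpose is to remove the slow invariant subspaces which obstruct the argument of \cite{FK83}.

Second, an event of probability bounded below at many dyadic time scales forces a large deviation estimate (Lemma \ref{lem-rec}).

Third, the \L ojasiewicz inequality provides a scale at which $\Pi$ can be constructed with controlled coefficients (Lemma \ref{lem-select}). The resulting bound in Theorem \ref{thm-mod}(i) is in the spirit of the a priori inequalities of Bochi \cite{Boc03} for the joint spectral radius and of Morris \cite{Mor16} for the pressure.

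Section \ref{S2} contains the algebraic lemmas, and Section \ref{S3} a criterion for large deviations. In Section \ref{S4} we verify this criterion. The three theorems are proved in Section \ref{S5}. Section \ref{S6} contains the example and some questions.

\section{The algebra generated by the matrices}\label{S2}

In Sections \ref{S2}--\ref{S4} we fix $d,A,c,R$ and $\mu\in\G_c(A)$. The letter $C$ denotes positive constants which depend only on $d,A,c,R$ and may change from one occurrence to the next. When $C$ occurs in the hypothesis of a statement, the constants in its conclusion may depend on it.

\subsection{Words of bounded length}
We first build the transition rules into the matrices. For $\bT\in\K_R$, let $\widehat T_i$ be the $md\times md$ block matrix whose $(i,j)$ block is $A_{ij}T_i$ for $1\le j\le m$, and whose other block rows vanish. Then $\widehat T_I=0$ if $I$ is not admissible. If $I=i_1\cdots i_n$ is admissible, the only nonzero block row of $\widehat T_I$ is row $i_1$, and its blocks are $A_{i_nj}T_I$. Hence
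\begin{equation}\label{e-hat}
\|T_I\|\le\|\widehat T_I\|\le\sqrt m\,\|T_I\|.
\end{equation}

Let $\Bl$ be the collection of nonzero tuples $\bB=(B_1,\ldots,B_m)$ which occur as a diagonal block when some $\widehat\bT$, $\bT\in\K_R$, is written in block upper triangular form in an orthonormal basis of $\CC^{md}$. In particular $\widehat\bT\in\Bl$. Write $\Alg(\bB)$ for the unital complex algebra generated by $\bB$.

We use the following theorem of Procesi \cite[Theorem 3.4]{Pro76}. There is an integer $r$, depending only on $m$ and $d$, such that every product of $r$ matrices taken from an $m$-tuple of complex $md\times md$ matrices is a linear combination of shorter products, with coefficients that are fixed polynomials in the entries of the tuple. We may take $r>m$.

Let $\W$ be the set of all words of length less than $r$, including the empty word. Any two admissible words can be joined by a word of $\W$. For $\bB\in\Bl$ the matrices $B_J$, $J\in\W$, span $\Alg(\bB)$, so we may define
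$$
|a|=\min\Big\{\sum_{J\in\W}|c_J|:\ a=\sum_{J\in\W}c_JB_J\Big\},\qquad a\in\Alg(\bB).
$$
Every linear map $\varphi$ from $\Alg(\bB)$ to a normed space satisfies
\begin{equation}\label{e-linear}
\|\varphi(a)\|\le|a|\max_{J\in\W}\|\varphi(B_J)\|.
\end{equation}

\begin{lem}\label{lem-alg}
Let $\bB\in\Bl$. Then the following properties hold.
\begin{itemize}
\item[(i)] $\|a\|\le C|a|$ and $|ab|\le C|a||b|$ for $a,b\in\Alg(\bB)$.
\item[(ii)] If $ij$ is admissible, then $B_i=B_iB_jb$ and $B_j=b'B_iB_j$ for some $b,b'\in\Alg(\bB)$ with $|b|,|b'|\le C$.
\item[(iii)] If $Ij$ is admissible, then $C^{-1}\|B_I\|\le\|B_{Ij}\|\le C\|B_I\|$. In particular, $\big|\log\|B_I\|\big|\le C|I|$ for admissible $I$.
\end{itemize}
\end{lem}

\begin{proof}
Linear relations between the matrices $\widehat T_I$ pass to diagonal blocks. By Procesi's theorem, $|B_I|\le C$ for $|I|<2r$. This gives (i).

For (ii), choose $K$ with $|K|\le m$ such that $ijKi$ is admissible. By the Cayley--Hamilton theorem, ${\rm Id}=\sum_{p=1}^dc_p(T_{ijK})^p$. Here $|c_p|\le C$, since $T_{ijK}$ and its inverse are bounded. Therefore
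$$
\widehat T_i=\sum_{p=1}^dc_p(\widehat T_{ijK})^p\,\widehat T_i,
$$
which gives the first identity. In the same way, $\widehat T_j$ is a bounded combination of the matrices $\widehat T_j(\widehat T_{Kij})^p$, $1\le p\le d$. This gives the second identity.

For nonempty $I$, (iii) follows from (ii). If $B_i\ne0$ and $ij$ is admissible, then $\|B_i\|\le C\|B_i\|\|B_j\|$, so $\|B_j\|\ge1/C$. Since $\bB\neq0$ and $A$ is irreducible, this bound holds for every $j$. This proves (iii) for the empty word.
\end{proof}

\subsection{Regular tuples}
For $\bT\in\K_R$, consider the matrix
$$
G(\bT)=\big(\tr(\widehat T_J\widehat T_{J'})\big)_{J,J'\in\W}.
$$
We call $\bT$ {\it $D$-regular} if all nonzero singular values of $G(\bT)$ are at least $e^{-D}$. The next lemma shows that the irreducible components of such a tuple can be separated at a controlled cost.

\begin{lem}\label{lem-unit}
Let $\bT\in\K_R$ be $D$-regular. Write $\widehat\bT$ in an orthonormal basis in block upper triangular form with irreducible diagonal blocks, and regard these blocks as representations of $\Alg(\widehat\bT)$. Let $\rho$ be one of them, and let $E$ be a matrix unit of the same size. Then there is $a\in\Alg(\widehat\bT)$ with $|a|\le Ce^D$ such that $\rho(a)=E$, and $\rho'(a)=0$ for every diagonal block $\rho'$ not isomorphic to $\rho$.
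\end{lem}

\begin{proof}
By the density theorem, the images of an element of $\Alg(\widehat\bT)$ in pairwise non-isomorphic irreducible representations can be prescribed arbitrarily. So some $a_0$ has the required images. Let $k$ be the number of diagonal blocks isomorphic to $\rho$. The vector $v$ with coordinates
$$
v_J=\tr(\widehat T_Ja_0)=k\tr(\rho(\widehat T_J)E),\qquad J\in\W,
$$
has norm at most $C$ and lies in the range of $G(\bT)$. Hence $v=G(\bT)(c_J)_{J\in\W}$ for some coefficients with $\sum|c_J|\le Ce^D$.

Put $a=\sum c_J\widehat T_J$. Then $\tr(b(a-a_0))=0$ for all $b\in\Alg(\widehat\bT)$. Take $b$ arbitrary on one isomorphism class of blocks and zero on the others. This shows that all diagonal blocks of $a-a_0$ vanish.
\end{proof}

No single value of $D$ works for all tuples. However, every tuple is very close to a regular one.

\begin{lem}\label{lem-select}
There is $M=M(m,d)$ with the following property. For every $\bT\in\K_R$ and every power of two $D_0\ge C$, there are a power of two $D\in[D_0,D_0^M]$ and a $D$-regular tuple $\bT'\in\K_R$ such that
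$$
\|\bT-\bT'\|\le e^{-D^7}.
$$
\end{lem}

\begin{proof}
Let $q=\#\W$. Let $s_1\ge\cdots\ge s_q$ be the singular values of $G(\cdot)$, and set $s_{q+1}=0$. These are Lipschitz semialgebraic functions on the compact semialgebraic set $\K_R$. Also $s_1\ge1$, since one entry of $G$ equals $md$. If $s_j$ has no zero, it is bounded below by a positive constant. Otherwise the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} gives
\begin{equation}\label{e-loj}
{\rm dist}(\bT,\{s_j=0\})\le C\,s_j(\bT)^{1/C},\qquad\bT\in\K_R.
\end{equation}

Put $D_j=D_0^{8^j}$. Let $j\ge1$ be the least index with $s_{j+1}(\bT)<2e^{-D_{j+1}}$, and take $D=D_j$. Then $s_j(\bT)\ge2e^{-D}$ and $s_{j+1}(\bT)<2e^{-D^8}$. If $D_0$ is large, $s_{j+1}$ must have a zero. By \eqref{e-loj} there is $\bT'\in\K_R$ with $s_{j+1}(\bT')=0$ and
$$
\|\bT-\bT'\|\le Ce^{-D^8/C}\le e^{-D^7}.
$$
Finally $s_j(\bT')\ge2e^{-D}-Ce^{-D^7}\ge e^{-D}$. Thus $\bT'$ is $D$-regular, and we may take $M=8^q$.
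\end{proof}

\section{A criterion for large deviations}\label{S3}

From now on $D\ge2$ is a power of two. For a nonempty admissible word $I$, let $\mu_I$ be the probability measure given by $\mu_I([w])=\mu([Iw])/\mu([I])$. Since $\mu$ is invariant,
\begin{equation}\label{e-avg}
\mu=\sum_{i=1}^m\mu([i])\,\mu_i.
\end{equation}

\begin{lem}\label{lem-rec}
There is $\gamma\in(0,1)$, depending only on $m,d,c$, with the following property. Let $Y(I,w)\in\R$ be defined whenever $I$ is nonempty and $Iw$ is admissible. Assume that $Y(I,w)=0$ for the empty word $w$, and that
$$
Y(I,ww')\le Y(I,w)+Y(Iw,w'),\qquad|Y(I,wj)-Y(I,w)|\le C
$$
for all words $w,w'$ and letters $j$ for which these terms are defined. Let $n$ be a power of two, and let $\mathcal S$ be a set of at least $\frac12\log_2D$ powers of two in $[D,n]$. Suppose that for every $I$ and every $t\in\mathcal S$,
\begin{equation}\label{e-hyp}
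\mu\left\{x:\begin{array}{l}\mbox{for some $K\in\W$, the word $IK(x|t)$ is admissible}\\ \mbox{and }Y(I,K(x|t))\le CD^{-\gamma}t\end{array}\right\}\ge\frac12.
\end{equation}
Then for every $I$ and every $N\ge1$,
$$
\mu_I\{x:\ Y(I,x|N)>C(D^{-\gamma}N+n)\}\le e^{-N/n}.
$$
\end{lem}

\begin{proof}
We begin by choosing $\gamma$. Put $p=c^{2r}/(2\#\W)$. Let $Z\ge0$ be a random variable with $\mathbb EZ\le4$ and $q:=\mathbb P(Z\le1)\ge p$. For $0<\tau<1$, H\"older's inequality gives
$$
\mathbb EZ^\tau\le q+4^\tau(1-q)^{1-\tau}.
$$
At $\tau=1/2$ the right-hand side equals $2-(1-\sqrt{1-q})^2$, which is less than $2$ for all $q\in[p,1]$. By compactness there is $\kappa\in(0,1)$, depending only on $p$, such that
\begin{equation}\label{e-gain}
\mathbb EZ^{(1+\kappa)/2}\le2
\end{equation}
for every such $Z$. Set $\gamma=\frac12\log_2(1+\kappa)$.

Fix $I$ and $t\in\mathcal S$. In \eqref{e-hyp}, a single $K$ serves for a set of words $w=x|t$ of total measure at least $1/(2\#\W)$. For these words, \eqref{e-class} gives $\mu_I([Kw])\ge c^{2r}\mu([w])$. Deleting the last $|K|$ letters of $Kw$ changes $Y$ by at most $C\le CD^{-\gamma}t$. So, after replacing $Y(I,w)$ by $Y(I,w)-CD^{-\gamma}|w|$, we may assume that
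\begin{equation}\label{e-p}
\mu_I\{x:\ Y(I,x|t)\le0\}\ge p\qquad\mbox{for all $I$ and all }t\in\mathcal S.
\end{equation}

Define
$$
Q_t(s)=\sup_I\int e^{sY(I,x|t)}\,d\mu_I(x),\qquad s>0.
$$
Since $\mu_I([ww'])=\mu_I([w])\mu_{Iw}([w'])$, we have $Q_{t+t'}(s)\le Q_t(s)Q_{t'}(s)$. Also $Q_1(s_0)\le2$ for some $s_0\ge1/C$.

Suppose that $Q_t(s)\le2$. Then $Q_{2t}(s)\le4$, so $Q_{2t}(s/2)\le2$ by Jensen's inequality. If $2t\in\mathcal S$, then \eqref{e-gain} and \eqref{e-p} give the better bound $Q_{2t}((1+\kappa)s/2)\le2$. Doubling $t$ from $1$ to $n$, we obtain
$$
Q_n(s)\le2\quad\mbox{ for }\ s=\frac{s_0(1+\kappa)^{\#\mathcal S}}{n}\ge\frac{D^\gamma}{Cn}.
$$

Let $\ell=\lfloor N/n\rfloor$. By Markov's inequality,
$$
\mu_I\{x:\ Y(I,x|\ell n)>2(\ell+1)/s\}\le2^\ell e^{-2(\ell+1)}\le e^{-N/n}.
$$
The lemma follows, because $2(\ell+1)/s\le CD^{-\gamma}(N+n)$ and $Y(I,x|N)\le Y(I,x|\ell n)+Cn$.
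\end{proof}

For $\bB\in\Bl$ and an idempotent $\Pi\in\Alg(\bB)$ of rank $k\ge1$, define
$$
\Theta_\Pi(w)=\max_{J,J'\in\W}\alpha_k(\Pi B_JB_wB_{J'}\Pi).
$$
The following proposition is the central step of the paper.

\begin{pro}\label{pro-crit}
Let $\bB\in\Bl$, and let $\Pi\in\Alg(\bB)$ be a nonzero idempotent with $|\Pi|\le e^{CD}$. Let $|\lambda|\le C$ and let $n$ be a power of two. Suppose that each of the inequalities
\begin{align}
\mu\{x:\ \|B_{x|t}\|\le e^{(\lambda+CD^{-\gamma})t}\}&\ge1/2,\label{e-up}\\
\mu\{x:\ \Theta_\Pi(x|t)\ge e^{(\lambda-CD^{-\gamma})t}\}&\ge1/2\label{e-low}
\end{align}
holds for at least $\frac12\log_2D$ powers of two $t\in[D^2,n]$. The two sets of values of $t$ may be different. Then for all $N\ge1$,
\begin{equation}\label{e-dev}
\mu\big\{x:\ \big|\log\|B_{x|N}\|-\lambda N\big|>C(D^{-\gamma}N+n)\big\}\le2e^{-N/n}
\end{equation}
and
\begin{equation}\label{e-mean}
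\int\big|\log\|B_{x|N}\|-\lambda N\big|\,d\mu(x)\le C(D^{-\gamma}N+n).
\end{equation}
\end{pro}

\begin{proof}
For the upper tail, take $Y(I,w)=\log\|B_w\|-\lambda|w|$. Any admissible $w$ can be joined to $I$ by some $K\in\W$, and $\|B_{Kw}\|\le C\|B_w\|$. Thus \eqref{e-up} implies \eqref{e-hyp}. The bound on the upper tail follows from Lemma \ref{lem-alg}(iii), Lemma \ref{lem-rec} and \eqref{e-avg}.

For the lower tail, define for nonempty admissible $I$
$$
F(I)=\log\max_{J\in\W}\|B_IB_J\Pi\|.
$$
We divide the argument into three steps.

{\bf Step 1.} {\it The function $F$ is finite and has bounded increments.} Let $Ij$ be admissible. Apply \eqref{e-linear} to $\varphi(a)=B_Ia\Pi$ and $a=B_jB_J$. This gives $F(Ij)\le F(I)+C$. By Lemma \ref{lem-alg}(ii), $B_IB_J=B_{Ij}bB_J$ with $|bB_J|\le C$. So \eqref{e-linear} also gives $F(I)\le F(Ij)+C$.

By \eqref{e-low}, there is a nonempty admissible word $w$ with $|w|\le n$ and $F(w)\ge-Cn$. Given a letter $i$, choose $K\in\W$ with $iKw$ admissible. The second identity in Lemma \ref{lem-alg}(ii) gives $B_w=b'B_{iKw}$ with $\|b'\|\le C$. Hence $F(iKw)\ge-Cn$. Removing letters from the right, we get
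\begin{equation}\label{e-start}
F(i)\ge-Cn,\qquad1\le i\le m.
\end{equation}
In particular $F$ is finite everywhere, and $|F(Ij)-F(I)|\le C$.

{\bf Step 2.} {\it Let $I$ be nonempty and admissible, and let $\Theta_\Pi(w)>0$. Then there is $K\in\W$ such that $IKw$ is admissible and}
\begin{equation}\label{e-growth}
F(IKw)\ge F(I)+\log\Theta_\Pi(w)-CD.
\end{equation}
Choose $J_0\in\W$ so that $P=B_IB_{J_0}\Pi$ has norm $e^{F(I)}$. Choose $J,J'\in\W$ so that $Z=\Pi B_JB_wB_{J'}\Pi$ satisfies $\alpha_k(Z)=\Theta_\Pi(w)$, where $k$ is the rank of $\Pi$.

The matrix $Z$ has rank $k$ and the same range as $\Pi$. Its Moore--Penrose inverse $Z^+$ has norm $1/\Theta_\Pi(w)$, and $ZZ^+$ is the orthogonal projection onto that range. Therefore $P=P\Pi=PZZ^+\Pi$, and so
$$
\|PZ\|\ge\frac{\Theta_\Pi(w)\|P\|}{\|\Pi\|}\ge\Theta_\Pi(w)\,e^{F(I)-CD}.
$$
On the other hand,
$$
PZ=B_I\,a\,B_wB_{J'}\Pi,\qquad\mbox{where }a=B_{J_0}\Pi B_J\mbox{ and }|a|\le e^{CD}.
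$$
By \eqref{e-linear}, there is $K\in\W$ with $\|B_IB_KB_wB_{J'}\Pi\|\ge e^{-CD}\|PZ\|$. This product is nonzero, so $IKw$ is admissible. This proves \eqref{e-growth}.

{\bf Step 3.} Put $Y(I,w)=F(I)-F(Iw)+\lambda|w|$. This function satisfies $Y(I,ww')=Y(I,w)+Y(Iw,w')$, and its increments are bounded by Step 1. For $t\ge D^2$ we have $D\le D^{-\gamma}t$. Hence \eqref{e-low} and \eqref{e-growth} imply \eqref{e-hyp}, and Lemma \ref{lem-rec} applies.

Since $F(iw)\le\log\|B_w\|+CD$, it follows from \eqref{e-start} that
$$
\log\|B_w\|-\lambda|w|\ge-Y(i,w)-Cn.
$$
Together with \eqref{e-avg}, this bounds the lower tail and proves \eqref{e-dev}.

Finally, the integrand in \eqref{e-mean} is at most $CN$, and $Ne^{-N/n}\le n$. So \eqref{e-mean} follows from \eqref{e-dev}.
\end{proof}

\section{Large deviations near regular tuples}\label{S4}

We apply Proposition \ref{pro-crit} twice: first to the irreducible components of a regular tuple, and then to all tuples close to it.

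\begin{lem}\label{lem-irr}
Let $\bB\in\Bl$. Suppose that every matrix unit $E_{pq}$ lies in $\Alg(\bB)$ and satisfies $|E_{pq}|\le Ce^D$. Then for every word $w$,
\begin{equation}\label{e-entry}
\max_{J,J'\in\W}|(B_JB_wB_{J'})_{11}|\ge e^{-CD}\|B_w\|.
\end{equation}
Moreover, there is $\lambda$ with $|\lambda|\le C$ such that for all $N\ge D^4$,
\begin{equation}\label{e-irr}
\int\big|\log\|B_{x|N}\|-\lambda N\big|\,d\mu(x)\le CD^{-\gamma}N.
\end{equation}
\end{lem}

\begin{proof}
We have $(B_w)_{pq}=(E_{1p}B_wE_{q1})_{11}$. Two applications of \eqref{e-linear} give \eqref{e-entry}. For $\Pi=E_{11}$, the left-hand side of \eqref{e-entry} is $\Theta_\Pi(w)$.

For each power of two $t\in[D^2,D^3]$, let $u_t$ be a median of $t^{-1}\log\|B_{x|t}\|$ with respect to $\mu$. Let $\lambda$ be a median of these $1+\log_2D$ numbers. Then $|\lambda|\le C$ by Lemma \ref{lem-alg}(iii). At least half of the values of $t$ satisfy $u_t\le\lambda$, and for them \eqref{e-up} holds. At least half satisfy $u_t\ge\lambda$, and for them \eqref{e-low} holds by \eqref{e-entry}. Now \eqref{e-irr} follows from \eqref{e-mean} with $n=D^3$.
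\end{proof}

\begin{pro}\label{pro-near}
Let $D\ge C$, let $\bT'\in\K_R$ be $D$-regular, and let $\bT\in\K_R$ satisfy $\|\bT-\bT'\|\le e^{-D^7}$. Then there is $\lambda\in\R$ such that for all $N\ge1$,
$$
\mu\big\{x:\ \big|\log\|T_{x|N}\|-\lambda N\big|>C(D^{-\gamma}N+D^6)\big\}\le2\exp(-N/D^6).
$$
\end{pro}

\begin{proof}
Write $\bB=\widehat\bT$ and $\bB'=\widehat{\bT'}$. By \eqref{e-hat}, it suffices to verify the hypotheses of Proposition \ref{pro-crit} for $\bB$, with $n=D^6$. We do so for every power of two $t\in[D^5,D^6]$.

{\bf Step 1.} {\it Growth of the regular tuple.} Put $\bB'$ in block upper triangular form as in Lemma \ref{lem-unit}. Let $\rho_1,\ldots,\rho_s$ be the diagonal blocks on which $\bB'$ is not zero. There is at least one, since arbitrarily long products $B'_I$ are nonzero. By Lemma \ref{lem-unit}, each of these blocks satisfies the hypothesis of Lemma \ref{lem-irr}. Let $\lambda^{(j)}$ be the number which that lemma assigns to $\rho_j$. Put $\lambda=\max_j\lambda^{(j)}$, and let $\rho$ be a block at which the maximum is attained.

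Cut an admissible word $w$ of length $t$ into words $w_1,\ldots,w_\ell$ of length $D^4$. By Lemma \ref{lem-alg}(iii),
$$
\|B'_{w_i}\|\le e^{CD^4}\quad\mbox{and}\quad\max_j\|\rho_j(B'_{w_i})\|\ge e^{-CD^4}.
$$
Conjugate by the block scalar matrix ${\rm diag}(1,\eta,\eta^2,\ldots)$, where $\eta=e^{-CD^4}$ with a sufficiently large constant. This multiplies each block above the diagonal by a positive power of $\eta$. The conjugate of $B'_{w_i}$ therefore has norm at most $C\max_j\|\rho_j(B'_{w_i})\|$. Undoing the conjugation in the whole product costs a factor $e^{CD^4}$. Thus
$$
\log\|B'_w\|-\lambda t\le CD^4+\sum_{i=1}^\ell\Big(C+\sum_{j=1}^s\big|\log\|\rho_j(B'_{w_i})\|-\lambda^{(j)}D^4\big|\Big).
$$
By \eqref{e-irr} and the invariance of $\mu$, the right-hand side has mean at most $CD^{-\gamma}t$ when $w=x|t$. We also apply \eqref{e-irr} to $\rho$ with $N=t$. By Markov's inequality, the words $w$ of length $t$ satisfying both
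\begin{equation}\label{e-good}
\|B'_w\|\le e^{(\lambda+CD^{-\gamma})t}\quad\mbox{and}\quad\|\rho(B'_w)\|\ge e^{(\lambda-CD^{-\gamma})t}
\end{equation}
have total measure at least $1/2$.

{\bf Step 2.} {\it Construction of the idempotent.} Let $a'=\sum_{J\in\W}c_JB'_J$, with $\sum|c_J|\le Ce^D$, be given by Lemma \ref{lem-unit} for $\rho$ and $E_{11}$. Let $k$ be the number of diagonal blocks isomorphic to $\rho$. Then $k$ diagonal blocks of $a'$ are idempotents of rank one, and the others vanish. In particular, the spectrum of $a'$ lies in $\{0,1\}$. By Schur's triangular form,
$$
\|(z-a')^{-1}\|\le e^{CD}\quad\mbox{ whenever }{\rm dist}(z,\{0,1\})\ge1/4.
$$

Set $a=\sum c_JB_J\in\Alg(\bB)$. Then $\|a-a'\|\le e^{CD-D^7}$. For large $D$, the spectrum of $a$ therefore lies within $1/4$ of $\{0,1\}$, and the idempotents
$$
\Pi=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-a)^{-1}dz,\qquad\Pi'=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-a')^{-1}dz
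$$
satisfy $\|\Pi-\Pi'\|\le e^{CD-D^7}$. The matrix $\Pi'$ has the same diagonal blocks as $a'$, so its trace is $k$. The trace of $\Pi$ is an integer close to $k$. Hence $\Pi$ has rank $k$.

By the Cayley--Hamilton theorem, $(z-a)^{-1}$ is a polynomial in $a$ of degree less than $md$. On the contour its coefficients are bounded by $C$, because the eigenvalues of $a$ are bounded and lie at distance at least $1/4$ from $z$. It follows from Lemma \ref{lem-alg}(i) that $\Pi\in\Alg(\bB)$ and $|\Pi|\le e^{CD}$.

{\bf Step 3.} {\it Verification of \eqref{e-up} and \eqref{e-low}.} Let $w$ satisfy \eqref{e-good}. By \eqref{e-entry}, there are $J,J'\in\W$ such that
$$
\chi=\rho(B'_JB'_wB'_{J'})_{11}\quad\mbox{satisfies}\quad|\chi|\ge e^{(\lambda-CD^{-\gamma})t}.
$$
The matrix $Z'=\Pi'B'_JB'_wB'_{J'}\Pi'$ is block upper triangular, and $k$ of its diagonal blocks are conjugate to $\chi E_{11}$. So $\chi$ is an eigenvalue of $Z'$ of multiplicity $k$. By Weyl's inequality,
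$$
|\chi|^k\le\alpha_1(Z')\cdots\alpha_k(Z')\le\|Z'\|^{k-1}\alpha_k(Z').
$$
Since $\|Z'\|\le e^{(\lambda+CD^{-\gamma})t}$, we conclude that $\alpha_k(Z')\ge e^{(\lambda-CD^{-\gamma})t}$.

Let $Z=\Pi B_JB_wB_{J'}\Pi$. Both $\|Z-Z'\|$ and $\|B_w-B'_w\|$ are at most $e^{CD^6-D^7}$. The bounds obtained for $\alpha_k(Z')$ and $\|B'_w\|$ are at least $e^{-CD^6}$. So for large $D$ the same bounds hold for $\alpha_k(Z)$ and $\|B_w\|$, with a larger $C$. This proves \eqref{e-up} and \eqref{e-low}.
\end{proof}

\section{The proofs of Theorems \ref{thm-ldt}--\ref{thm-dim}}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm-ldt}]
We first take $k=1$. Let $\bT\in\K_R$ and let $D_0$ be a large power of two. By Lemma \ref{lem-select}, the conclusion of Proposition \ref{pro-near} holds for some $D\in[D_0,D_0^M]$ and some $\lambda$. Letting $N\to\infty$ in it gives $|\lambda-\lambda_1(\bT,\mu)|\le CD^{-\gamma}$. Hence there is a constant $C_1$ such that
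$$
\mu\big\{x:\ \big|\log\|T_{x|n}\|-n\lambda_1(\bT,\mu)\big|>C_1(D_0^{-\gamma}n+D_0^{6M})\big\}\le2\exp(-n/D_0^{6M})
$$
for all $n\ge1$.

Given $\epsilon\in(0,1]$, choose $D_0\le C\epsilon^{-1/\gamma}$ with $C_1D_0^{-\gamma}\le\epsilon/2$, and put $\beta=1+6M/\gamma$. If $n\ge2C_1D_0^{6M}/\epsilon$, the required estimate follows. Otherwise $\epsilon^\beta n\le C$, and the estimate is trivial once its constant is large enough.

For general $k$, apply this case to the exterior powers $(\wedge^kT_i)_{i=1}^m$ and $(\wedge^{k-1}T_i)_{i=1}^m$, with $\epsilon/2$ in place of $\epsilon$ and $R^d$ in place of $R$. The result follows because $\alpha_k(T_I)=\|\wedge^kT_I\|/\|\wedge^{k-1}T_I\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mod}]
The first inequality in (i) follows from subadditivity. The second follows from Theorem \ref{thm-ldt} with $\epsilon=n^{-\theta}$ and $\theta=1/(2\beta)$, since $|\log\alpha_k(T_{x|n})|\le n\log R$. Thus $\Lambda_k$ is a uniform limit of continuous functions on $\K_R\times\G_c(A)$. This proves (i).

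From now on we omit $\mu$ from the notation. Write $S_i=\wedge^kT_i$ and $\delta=\|\bT-\bT'\|$. We may assume that $0<\delta<1/2$. The integrand in \eqref{e-Ln} is $\log\|S_{x|n}\|$, and $\|S_{x|n}\|\ge R^{-kn}$. Changing one factor at a time, we find a constant $C_2$ with
\begin{equation}\label{e-lip}
|L_{k,n}(\bT)-L_{k,n}(\bT')|\le e^{C_2n}\delta,\qquad n\ge1.
\end{equation}
Part (ii) follows from (i) and \eqref{e-lip} on taking
\begin{equation}\label{e-n}
n=\Big\lceil\frac{\log(1/\delta)}{2C_2}\Big\rceil.
\end{equation}

For (iii) we use a three-term version of the avalanche principle of Goldstein and Schlag \cite{GS01}; this route from large deviations to continuity is developed in \cite{DK16}. For letters $i,j$ and a nonzero matrix $P$, put
$$
f(P)=\log\|S_iPS_j\|-\log\|S_iP\|-\log\|PS_j\|+\log\|P\|.
$$
The function $f$ is invariant under scaling and vanishes on matrices of rank one. It is $C$-Lipschitz on the unit sphere, because $S_i^{\pm1}$ and $S_j^{\pm1}$ are bounded. Comparing $P$ with its best rank one approximation gives $|f(P)|\le C\alpha_2(P)/\alpha_1(P)$.

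Take $i=x_1$, $P=S_{x_2\cdots x_{n+1}}$ and $j=x_{n+2}$, and integrate. We get
$$
|L_{k,n+2}(\bT)-2L_{k,n+1}(\bT)+L_{k,n}(\bT)|\le C\int\frac{\alpha_{k+1}(T_{x|n})}{\alpha_k(T_{x|n})}\,d\mu(x).
$$
By Theorem \ref{thm-ldt} with $\epsilon=g/4$, the right-hand side is at most $C\exp(-g^\beta n/C)$. So the differences $L_{k,n+1}(\bT)-L_{k,n}(\bT)$ converge. Their limit must be $\Lambda_k(\bT)$, and
$$
\big|\Lambda_k(\bT)-\big(L_{k,n+1}(\bT)-L_{k,n}(\bT)\big)\big|\le C_g\exp(-g^\beta n/C).
$$
The same holds for $\bT'$. Combining these bounds with \eqref{e-lip} and \eqref{e-n} proves the inequality in (iii). By (i), a gap at one tuple persists on a neighbourhood of it. Since $\Lambda_0=0$ and $\Lambda_d=\sum_i\mu([i])\log|\det T_i|$ is smooth, the last assertion of (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dim}]
Let $\bT,\bT'\in\mathcal U$, and suppose that $s=\Delta(\bT,\mu)$ exceeds $s'=\Delta(\bT',\mu)$. Then $s'<d$, so $h(\mu)+\Lambda_{s'}(\bT')=0$. Also $h(\mu)+\Lambda_s(\bT)\ge0$, and every exponent of $\bT$ is at most $-\log2$. Therefore
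$$
(s-s')\log2\le\Lambda_{s'}(\bT)-\Lambda_{s'}(\bT')\le\max_{k\in\{\lfloor s'\rfloor,\lceil s'\rceil\}}|\Lambda_k(\bT)-\Lambda_k(\bT')|.
$$
Part (i) now follows from Theorem \ref{thm-mod}(ii). By (i), on a small neighbourhood of a given tuple the maximum involves only integers within distance $1$ of the dimension at that tuple. So (ii) follows from Theorem \ref{thm-mod}(iii).
\end{proof}

\section{Final remarks and questions}\label{S6}

We first show that the question of \cite{FLM} has a negative answer in general. For an analytic set $E\subset\Sigma$, the almost sure Hausdorff dimension of $\pi^\ba(E)$ is $\min\{d,\dim_\M E\}$. Here $\dim_\M E$ is the critical exponent of the net measure which, for $s\le1$, gives the cylinder $[I]$ the weight $\|T_I\|^s$. If an ergodic measure $\mu$ is supported on $E$, then $\Delta(\bT,\mu)\le\dim_\M E$; see \cite[Theorem 1.4 and Remark 5.3]{FLM}. The example below uses the familiar device of sending an expanding direction to a contracting one, as in \cite{Kif82}.

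\begin{ex}\label{ex-1}
Let $H={\rm diag}(2,1/2)$ and let $O_\vartheta$ be the rotation by $\vartheta$. For a word $W$ over $\{1,2\}$, let $W(\vartheta)$ be the product obtained by substituting $H$ for $1$ and $O_\vartheta$ for $2$. We construct words $W_n$, in each of which more than half of the letters equal $1$. Start with $W_0=1$.

Given $W_n$, the matrix $W_n(0)$ is a positive power of $H$. Choose $\ell>n$ so large that, for $0\le\vartheta\le\pi/\ell$, the matrix $W_n(\vartheta)$ is hyperbolic with eigenlines close to the axes. By the intermediate value theorem, there is $\vartheta_n$ in this interval such that $O_{\vartheta_n}^\ell$ maps the expanding line of $W_n(\vartheta_n)$ to its contracting line. In the eigenbasis one sees that $W_n(\vartheta_n)^aO_{\vartheta_n}^\ell W_n(\vartheta_n)^a$ stays bounded as $a\to\infty$. Put $W_{n+1}=W_n^a\,2^\ell\,W_n^a$, with $a$ so large that more than half of its letters equal $1$ and
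$$
\|W_{n+1}(\vartheta_n)\|\le e^{|W_{n+1}|/(n+1)}.
$$

Let $X$ be the orbit closure of the sequence $\lim_nW_n$. For each $n$, this sequence is a concatenation of copies of $W_{n+1}$ and of the letter $2$. Hence $X$ has zero entropy, and every word $w$ of $X$ satisfies $\|w(\vartheta_n)\|\le C_ne^{|w|/(n+1)}$. Also, $X$ carries an ergodic measure $\nu$ with $\nu([1])\ge1/2$.

Now use the alphabet $\{1,2\}\times\{1,2\}$, and define $\bT^\vartheta$ by $T_{(1,j)}=H/8$ and $T_{(2,j)}=O_\vartheta/8$. Let $E=X\times\{1,2\}^\N$, and let $\mu$ be the product of $\nu$ with the uniform Bernoulli measure. Then $\mu$ is ergodic and has entropy $\log2$. At $\vartheta=0$ we have $\lambda_1\ge-\frac52\log2$, so
$$
\dim_\M E\ge\Delta(\bT^0,\mu)\ge2/5.
$$
At $\vartheta=\vartheta_n$, covering $E$ by cylinders of equal length gives
$$
\Delta(\bT^{\vartheta_n},\mu)\le\dim_\M E\le\frac{\log2}{3\log2-1/(n+1)}.
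$$
The right-hand side tends to $1/3$, while $\vartheta_n\to0$. So both quantities are discontinuous at $\bT^0$.
\end{ex}

The exponent $\beta$ given by our proof is very large. Diagonal matrices show that $\beta\ge2$ is necessary in Theorem \ref{thm-ldt}. We do not know whether $\beta=2$ is always sufficient.

By recoding, Theorems \ref{thm-ldt} and \ref{thm-mod} apply to cocycles that depend on any fixed finite number of coordinates. The constants depend on that number. We therefore do not settle Viana's conjecture \cite{Via14} that the exponents are continuous among all fibre-bunched H\"older cocycles. An extension of Theorem \ref{thm-ldt} to that class would be relevant to the Lyapunov dimension of the nonlinear systems studied in \cite{FSi}.

Finally, equilibrium measures of the singular value function need not satisfy \eqref{e-class}. It would be interesting to know whether $\Delta(\cdot,\mu)$ is continuous for every fixed measure $\mu$ of this kind.

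\end{document}
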